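# Extended states and Ohm's law in the bulk of the Gaussian Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson model on $\mathbb Z^d$, $d\ge3$, with a Gaussian potential of small but fixed variance. On any compact part of the band that avoids finitely many exceptional energies, we prove three results. An entrywise local law holds in infinite volume up to the real axis. The spectrum is purely absolutely continuous. Arbitrarily large samples obey Ohm's law, with the Drude conductivity to leading order.

## 1. Introduction

Let $\Delta$ be the adjacency operator of $\mathbb Z^d$, $d\ge 3$, with symbol $e(k)=2\sum_j\cos k_j$. We study
$$H=\Delta+V,\qquad V_x\ \text{ i.i.d. } \mathcal N(0,\lambda^2).$$

### Previous results

Erdős, Knowles, Yau and Yin [1] proved a local law for matrices with a general variance profile. Their motivation was the Anderson transition, and they named as the key open problem a local law for band matrices below the inverse band width. This has since been achieved [2–6], with a band width that grows with the volume. In two dimensions, growth slightly faster than logarithmic suffices [6].

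For the Anderson model, absolutely continuous spectrum has long been known on trees [7]. On $\mathbb Z^d$, Erdős, Salmhofer and Yau [8] proved diffusion up to times $\lambda^{-2-c}$. Black, Drogin and Hernández [9] obtained a local law and a diffusion profile for Gaussian potentials at $\operatorname{Im}z\sim\lambda^{2+c}$.

In October 2026, OpenAI released a preprint [10] claiming one open interval of purely absolutely continuous spectrum at weak disorder in each dimension $d\ge3$. We rely on [6, 11] for its statement and use nothing from it. Lai and Yang [6] note that a quantitative description of the extended states remains open.

We give such a description, throughout the bulk of the band.

### The result

Let $m(z)$ be the solution with $\operatorname{Im}m>0$ of
$$m(z)=M_{00}(z),\qquad M(z)=(\Delta-z-\lambda^2m(z))^{-1}.$$
It extends continuously to the real axis and satisfies $|m|\le\lambda^{-1}$ [12]. Fix a compact set
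$$J\subset(-2d,2d)\setminus\big(\{0\}\cup(2d+4\mathbb Z)\big).$$
Thus $J$ avoids $0$ and the critical values of $e$. As $\lambda\to0$, $m(E)\to(\Delta-E-i0)^{-1}_{00}$ uniformly on $J$, so $\operatorname{Im}m\asymp1$ there.

To define conductance, fix nonempty bounded open convex sets with $\overline{U_1}\subset U_0\subset\mathbb R^d$. For $R\in\mathbb N$, the *reservoirs* are $S_1=\mathbb Z^d\cap RU_1$ and $S_0=\mathbb Z^d\setminus RU_0$. The *sample* $\Lambda$ is the rest of $\mathbb Z^d$. The reservoirs are absorbing:
$$G^\Lambda(z)=\big(\Delta+V1_\Lambda-z-\lambda^2m(z)1_{\Lambda^c}\big)^{-1}.$$
With $\eta_0=\lambda^2\operatorname{Im}m(E)$, the Landauer conductance and the Drude conductivity are
$$\mathsf g_R(E)=4\eta_0^2\sum_{a\in S_1,\,b\in S_0}|G^\Lambda_{ab}(E)|^2,\qquad \sigma_\lambda(E)=2\eta_0^2\sum_x x_1^2\,|M_{0x}(E)|^2 .$$
Let $\operatorname{Cap}$ be the infimum of $\int|\nabla\Psi|^2$ over functions equal to $1$ on $U_1$ and to $0$ outside $U_0$.

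**Theorem 1.** There is $c>0$ such that, for every $N$ and all sufficiently small $\lambda>0$, the following hold.

**(a) Local law.** For all $E\in J$ and $x,y\in\mathbb Z^d$,
$$\limsup_{\eta\downarrow0}\ \mathbb P\Big(\big|(H-E-i\eta)^{-1}_{xy}-M_{xy}(E)\big|>\lambda^c\Big)\le\lambda^N .$$

**(b) Extended states.** Almost surely $J\subset\sigma_{\rm ac}(H)$, and $H$ has no singular spectral measure on $J$.

**(c) Ohm's law.** For every $E\in J$, almost surely,
$$\limsup_{R\to\infty}\left|\frac{\mathsf g_R(E)}{\sigma_\lambda(E)\operatorname{Cap}\,R^{d-2}}-1\right|\le\lambda^c .$$
As $\lambda\to0$, $\lambda^2\sigma_\lambda(E)$ tends to the average of $(\partial_1e)^2$ with respect to $\delta(e(k)-E)\,dk$.

The limits $\eta\downarrow0$ and $R\to\infty$ are taken at fixed $\lambda$. By (b), extended states carry all but $o(1)$ of the density of states as $\lambda\to0$. The same operator is localized at large $|E|$ [13, 14].

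The proof uses the Gaussian law. We do not prove that $R^{2-d}\mathsf g_R$ converges, and we do not treat diffusion in time or eigenvalue statistics.

### Method

We reveal $V$ along Brownian motions and represent the unrevealed variance $\tau$ by a self-energy with imaginary part $\eta\asymp\tau$. The resolvent $G$ is then a martingale, as in the method of random characteristics [15]. Resolvent flows that close at the level of two resolvents appear in [5, 6]. We add two mechanisms.

1. The numbers $\eta_a\eta_b|G_{ab}|^2$ form an electrical network. The drift of the flow merely adds resistors in series. The noise is bounded by the network's own Dirichlet form, with a power of $\tau$ to spare. This step is inspired by randomized Gaussian elimination [16].

2. In a large volume these estimates fail in some boxes. There we temporarily replace the potential by a typical one. Much later we restore the true values one site at a time. Before each restoration we reveal all remaining randomness at the sites it would damage. Failures are counted as in multiscale analysis [13].

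### Conventions

Fix $E\in J$ and put $\tau_0=\lambda^2$. Distances are in the sup norm, and $Q(y,r)$ is the cube of radius $r$ about $y$. Constants do not depend on $\lambda$, $R$ or the scale $\tau\le\tau_0$.

An event has *overwhelming probability* if it fails with probability $O(\tau^N)$ for every $N$. As in [1], $X\prec Y$ means that for each $\delta>0$ we have $X\le\tau^{-\delta}Y$ with overwhelming probability. Errors smaller than an arbitrarily high power of $\tau$ are *negligible* and will be omitted.

We use two facts about continuous martingales started at $0$ and stopped by time $\tau$.

**(M1)** If $\langle X\rangle\le\tau^{-C}$, then $\sup|X|^2\prec\langle X\rangle$. This follows from the exponential martingale inequality and a dyadic decomposition of $\langle X\rangle$.

**(M2)** Let $dX=\sum_xA_x\,dW_x$ with real symmetric matrices $A_x$. Suppose $\sum_xA_x^2\le v/\tau$ and $\operatorname{tr}\sum_xA_x^2\le\tau^{-C}$, where $v\ge\tau^C$ is deterministic. Then $\sup\|X\|\prec\sqrt v$.

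Indeed, Itô's formula gives $\frac d{dt}\mathbb E\operatorname{tr}X^{2p}\le p(2p-1)\,\mathbb E\operatorname{tr}(X^{2p-2}\sum_xA_x^2)$. By induction, $\mathbb E\operatorname{tr}X^{2p}\le C_pv^{p-1}\tau^{-C}$. Now apply Doob's inequality.

## 2. Estimates for $M$

Put $p_0=\eta_0\operatorname{Im}m$ and $\omega(\xi)=\sum_j|e^{i\xi_j}-1|^2$. Let $\hat{\mathcal E}_0$ be the symbol of the form
$$\mathcal E_0(f)=\tfrac12\sum_{a,b}\eta_0^2|M_{ab}|^2(f_a-f_b)^2 .$$

**Lemma 2.** There is $\theta\in(0,\frac14]$ such that, with
$$\alpha=\theta/10,\qquad\beta=\alpha\theta/400,\qquad\kappa=\tau_0^{-\alpha/100},$$
both $\sum_x|M_{0x}|^4$ and the operator norm of $(M_{ab}^2)_{a,b}$ are at most $\tau_0^{2\alpha-1}$. Moreover,
$$c\big(\tau_0^{-1}+\tau_0/\omega\big)\le1/\hat{\mathcal E}_0\le p_0^{-1}+\tau_0^{\beta-1}+\kappa\tau_0/\omega. \tag{1}$$

*Proof.* The symbol of $M$ is $h=(e-E-\tau_0m)^{-1}$. With normalized measure on the torus, $\|h\|_2^2=\tau_0^{-1}$ and $\|h\|_1\le C\log\tau_0^{-1}$.

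We first show that no nonzero $\phi=\sum_j(a_j\cos k_j+b_j\sin k_j)$ vanishes on an open piece of a level set $\{e=E'\}$ with $E'$ near $J$. Shrink the piece so that all $\sin k_j\neq0$. On it $\nabla\phi$ is parallel to $\nabla e$, so $b_j\cot k_j-a_j$ does not depend on $j$. Since $d\ge3$, any two coordinates vary independently. Hence all $b_j=0$ and $\phi$ is a multiple of $e$. This is impossible because $E'\ne0$.

By analyticity, at each point some tangential derivative of $\phi$ is nonzero. The one-dimensional sublevel set estimate and compactness give $\theta\in(0,\frac14]$ such that $\{|\phi|\le s\|\phi\|\}$ has surface measure at most $Cs^{4\theta}$, uniformly in $\phi$ and $E'$.

Apply this to $\phi=e(\cdot+\xi)-e$, whose norm is $\asymp|\xi|$ for $\xi\in[-\pi,\pi]^d$. We claim that
$$\int|h(k)h(k+\xi)|\,dk\le C\tau_0^{-1}(\tau_0/|\xi|)^\theta. \tag{2}$$
We may assume $|\xi|\ge\tau_0$. Put $u=\sqrt{\tau_0|\xi|}$. On $\{|\phi|\le u\}$ the coarea formula gives $\int|h|^2\le C\tau_0^{-1}(\tau_0/|\xi|)^{2\theta}$. Elsewhere one of the two factors is at most $2/u$, and $\int|h|^21_{|h|\le2/u}\le C/u$. Cauchy–Schwarz gives (2).

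The left side of (2) dominates the Fourier transforms of $|M_{0x}|^2$ and $M_{0x}^2$. It is at most $\tau_0^{-1}$, and its integral over $\xi$ is $\|h\|_1^2$. Plancherel's identity, split at $|\xi|=\tau_0^{1/2}$, gives
$$\sum_x|M_{0x}|^4\le C\tau_0^{\theta/2-1}\log^2\tau_0^{-1}+C\tau_0^{d/2-2}.$$

For the operator norm, use (2) when $|\xi|\ge c$. For $|\xi|<c$, write
$$h(k)h(k+\xi)=\int_0^1(e_s(k)-E-\tau_0m)^{-2}ds,\qquad e_s=(1-s)e+se(\cdot+\xi).$$
The density of states of $e_s$ is uniformly smooth near $J$, so the integral over $k$ is bounded.

Finally, $\hat{\mathcal E}_0(\xi)=\frac12\eta_0^2\|h(\cdot+\xi)-h\|_2^2\le C\min(\tau_0,|\xi|^2/\tau_0)$. By (2), $\hat{\mathcal E}_0\ge p_0(1-C(\tau_0/|\xi|)^\theta)$. Since $\hat{\mathcal E}_0^{1/2}$ is subadditive, we also get $\hat{\mathcal E}_0\ge c\min(\tau_0,|\xi|^2/\tau_0)$. Use the first lower bound for $|\xi|\ge\tau_0^{1-\alpha/300}$ and the second otherwise. This gives (1). ∎

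## 3. States and their networks

From now on $R\ge\tau_0^{-1}$ and $(2|\Lambda|)^{-1}\le\tau\le\tau_0$. Put
$$\epsilon=\tau^\alpha,\qquad L=\lceil\tau^{-6}\rceil .$$

A *state at scale $\tau$* consists of a set $\mathcal A\subset\Lambda$ of *open* sites, a real potential $v$ supported in $\Lambda$, a complex self-energy $\zeta$, and a remaining variance $\tau_a\in\{\tau,\tau/2\}$ at each open site. The other sites of $\Lambda$ are *closed*. We require $\zeta=0$ on closed sites, $\zeta=\tau_0m$ on the reservoirs, and $\eta:=\operatorname{Im}\zeta>0$ on $\mathcal O:=\mathcal A\cup\Lambda^c$. Define
$$G=(\Delta-E+v-\zeta)^{-1},\qquad\rho_x=\operatorname{Im}G_{xx}.$$
The *initial state* has $\mathcal A=\Lambda$, $v=0$, $\zeta=\tau_0m$ and $\tau_a=\tau_0$. In it $G=M$.

The inverse always exists. The operator is a finite-rank perturbation of $M^{-1}$, and a null vector would vanish on $\mathcal O$. But the image of a nonzero finitely supported vector has at least two nonzero entries, as one sees at extreme points of the support.

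The matrix $G$ is symmetric. The Ward identity $\operatorname{Im}G=G^*\eta G$ gives
$$\sum_b\eta_b|G_{xb}|^2=\rho_x,\qquad\|\eta^{1/2}G\eta^{1/2}\|\le1. \tag{3}$$
The support argument shows that $G\delta_x$ is not finitely supported, so $\rho_x>0$ for every $x$.

Define matrices on $\mathcal A$ by $P_{ab}=|G_{ab}|^2$ and $T_{ab}=G_{ab}^2$. Norms of rows, such as $\|G_{a\cdot}\|_p$, are taken over $\mathcal A$.

### Decay

Give length $0$ to edges with a closed endpoint and length $1$ to all other edges. Let $\operatorname{dist}_0$ be the resulting pseudometric. A *cluster* is a connected component of edges of length $0$.

**Lemma 3.** If $\eta\ge c\tau$ on $\mathcal O$, then for every site $x$, open or not,
$$\sum_be^{c'\tau\operatorname{dist}_0(x,b)}\eta_b|G_{xb}|^2\le2\rho_x. \tag{4}$$
If all clusters have diameter at most $\tau^{-4}$, it follows that $|G_{xb}|^2\le C\tau^{-1}\rho_xe^{-c\tau^5|x-b|}$ for $b\in\mathcal O$. Both statements remain true if closed sites are given any $\eta\ge0$.

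*Proof.* Let $\psi=G\delta_x$ and $w=\exp(c'\tau\min\{\operatorname{dist}_0(x,\cdot),n\})-1$. Pair the equation for $\psi$ with $w\psi$ and take imaginary parts. Since $w_x=0$,
$$\sum w\eta|\psi|^2\le\sum_{a\sim b}|w_a-w_b||\psi_a||\psi_b|\le\tfrac12\sum(w+1)\eta|\psi|^2 .$$
The last step holds for small $c'$, because only edges inside $\mathcal O$ contribute. Let $n\to\infty$ and use (3). ∎

### The network

Put $\gamma_{ab}=\eta_a\eta_b|G_{ab}|^2$ and $p_a=\eta_a\rho_a=\sum_b\gamma_{ab}$. Define
$$\mathcal E(f)=\tfrac12\sum_{a,b\in\mathcal O}\gamma_{ab}(f_a-f_b)^2=\tfrac12\big\|\eta^{1/2}[G,f]\eta^{1/2}\big\|_{\rm HS}^2 .$$
A real function $f$ on $\mathcal O$ is *admissible* if it vanishes on $S_0$ and equals a constant $f_*$ on $S_1$. On admissible functions, $\mathcal E$ is a matrix indexed by $\mathcal A\cup\{*\}$. Set
$$\Gamma=\mathcal E^{-1},\qquad K=\Gamma-p^{-1}1_{\mathcal A}.$$
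Let $\Gamma_0,K_0$ be these matrices in the initial state. Matrices are tacitly restricted to the current index set. For symmetric matrices, $|X|\le Y$ means $-Y\le X\le Y$.

For finitely supported $g$ on $\mathbb Z^d$, define the reference energy
$$\mathcal D(f,g)=\tau\sum_{a\in\mathcal A}(f_a-g_a)^2+\mathcal D_0,\qquad \mathcal D_0=\tau_0\sum_{a\notin\Lambda}(f_a-g_a)^2+\tau_0^{-1}\|\nabla g\|_2^2 .$$
Write $\mathcal D(f,g)=\sum_z\mathsf e_z(f,g)$, where $\mathsf e_z$ collects the terms at $z$. The inverse of the form $\mathcal D(f)=\inf_g\mathcal D(f,g)$ is
$$\Gamma_\circ=\tau^{-1}1_{\mathcal A}+\mathcal G,\qquad\langle q,\mathcal Gq\rangle=\sup_{f_*,g}\Big\{2\sum_{a\in\Lambda}q_ag_a+2q_*f_*-\mathcal D_0\Big\}.$$
The matrix $\mathcal G$ does not depend on $\tau$.

Since $d\ge3$, the Sobolev inequality gives $\|g\|_6\le C\|\nabla g\|_2$. Comparing $f_*$ with the mean of $g$ on $S_1$ gives $f_*^2\le C(\tau_0^{-1}R^{-d}+R^{-d/3})\mathcal D_0$. Hence
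$$\|g\|_6^2\le C\tau_0\mathcal D_0,\qquad f_*^2\le C\tau^{1/3}\mathcal D_0,\qquad\langle q,\mathcal Gq\rangle\le C\tau_0\|q\|_{\ell^{6/5}(\Lambda)}^2+C\tau^{1/3}q_*^2. \tag{5}$$

The form with symbol $(s+t/\omega)^{-1}$ equals $\inf_g\{s^{-1}\|f-g\|_2^2+t^{-1}\|\nabla g\|_2^2\}$. Therefore (1) implies
$$\Gamma_0\ge c\,\mathcal G,\qquad K_0\le\tau_0^{\beta-1}1_\Lambda+\kappa\mathcal G. \tag{6}$$

### Regular states

A state is *regular* if the following hold for all $a\in\mathcal A$.

- **(R1)** $|G_{aa}-m|\le\frac1{10}\operatorname{Im}m$ and $|\zeta_a-\tau_aG_{aa}|\le\tau\epsilon^{1/4}$.
- **(R2)** $\|G_{a\cdot}\|_4^4\le\epsilon/\tau$.
- **(R3)** $\|T\|\le\tau^{\beta-1}$.
- **(R4)** $\mathcal E$ is invertible and $|K-K_0|\le\tau^{\beta-1}1_{\mathcal A}+\tau_0^\beta\mathcal G$.
- **(R5)** All clusters have diameter at most $\tau^{-4}$.

The initial state is regular by Lemma 2. In a regular state, $\eta_a\asymp\tau$, $\rho_a\asymp1$ and $\|G_{a\cdot}\|_2^2\le C/\tau$ on $\mathcal A$. Also
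$$c\,\Gamma_\circ\le\Gamma\le C\kappa\Gamma_\circ,\qquad K\le C\tau^{\beta-1}1_{\mathcal A}+C\kappa\mathcal G. \tag{7}$$
The upper bounds follow from (6) and (R4). These also give $\Gamma\ge c\mathcal G-C\tau^{-1}1_{\mathcal A}$. Testing with $f_*=0$ gives $\Gamma\ge c\tau^{-1}1_{\mathcal A}$, and a convex combination gives the lower bound.

The next lemma contains the estimates that close the flow.

**Lemma 4.** In a regular state, let $a\in\mathcal A$, let $w\in\ell^2(\mathcal O)$, and put $X_x=\sum_bw_b\eta_b^{1/2}G_{bx}$. Then
$$\sum_{x\in\mathcal A}|X_x|^2\le\frac C\tau\|w\|^2,\qquad\sum_{x\in\mathcal A}P_{ax}|X_x|^2\le\frac{C\sqrt\epsilon}\tau\|w\|^2, \tag{8}$$
$$\tau\|(P^2)_{a\cdot}\|_2\le C\tau^{\beta/2}(\epsilon/\tau)^{1/2}. \tag{9}$$

*Proof.* The first bound follows from (3), as does $|X_x|^2\le C\|w\|^2$. Thus $\sum|X_x|^4\le C\|w\|^4/\tau$. The second bound now follows from Cauchy–Schwarz and (R2).

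For (9), note that $\Gamma_{\mathcal{AA}}\ge(p-\gamma_{\mathcal{AA}})^{-1}$. Since $(1-t)^{-1}\ge1+t$ for $t<1$, we get $\gamma\le pKp$ on $\mathcal A$. So for $\nu\ge0$, (5) and (7) give
$$\tau\langle\nu,P\nu\rangle\le C\tau^\beta\|\nu\|_2^2+C\tau\|\nu\|_1^{4/3}\|\nu\|_2^{2/3}.$$
Take $\nu=\mu+\tau P\mu$ with $\mu=P_{a\cdot}$. The matrix $\tau P$ is bounded on $\ell^1$ and $\ell^2$, so $\|\nu\|_1\le C/\tau$ and $\|\nu\|_2^2\le C\epsilon/\tau$. The right side is therefore at most $C\tau^\beta\epsilon/\tau$. The left side is at least $2\|\tau P\mu\|_2^2$. ∎

## 4. Three operations

An operation changes the state on a set $B\subset Q(y,L)$. We call $y$ its *centre*. Below, the $W_x$ are independent standard Brownian motions.

- **Halving** a set $B$ of open sites with $\tau_x=\tau$. On $B$, run $dv_x=dW_x$ and $d\zeta_x=-G_{xx}\,dt$ for time $\tau/2$. Then set $\tau_x=\tau/2$.
- **Closing** a set $B$ of open sites with $\tau_x=\tau$. On $B$, run $dv_x=dW_x$ and $\zeta_x(t)=(1-t/\tau)\zeta_x(0)$ for time $\tau$. Then declare $B$ closed.
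- **Inserting** at a closed site $x$, with $B=\{x\}$. Change $v_x$ by an arbitrary real number.

Primes denote quantities after an operation, and $Y=G'-G$. For $a\in\mathcal A'$ put $r_a=(1/\eta'_a-1/\eta_a)/\rho_a$. This vanishes unless $a$ is halved.

The *classical outcome* of the operation is the form $\bar{\mathcal E}$ whose inverse is $\Gamma+r$, restricted to $\mathcal A'\cup\{*\}$. Equivalently,
$$\bar{\mathcal E}(f)=\min_{\hat f=f\text{ off }B}\Big\{\mathcal E(\hat f)+\sum_{a\text{ halved}}(f_a-\hat f_a)^2/r_a\Big\}. \tag{10}$$

The operation is *small* if the following hold.

- **(S1)** $|Y_{ab}|\le\epsilon^{1/3}$ for $a,b\in\mathcal A$, and $\zeta_a-\tau_aG_{aa}$ changes by at most $2\tau\epsilon^{1/3}$ for $a\in\mathcal A'$.
- **(S2)** $\|Y_{a\cdot}\|_4\le\tau^{\beta/5}(\epsilon/\tau)^{1/4}$ for $a\in\mathcal A$.
- **(S3)** $\|T'-T\|\le\tau^{\beta/5}\tau^{\beta-1}$.
- **(S4)** $|\mathcal E'-\bar{\mathcal E}|\le\epsilon^{1/10}\bar{\mathcal E}$.
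- **(S5)** $|Y_{ab}|\le\tau^{-C}\exp\big(-c\tau^5[\operatorname{dist}(a,B)+\operatorname{dist}(b,B)]\big)$ for $a,b\in\mathcal O$.

During either flow, (S5) follows from Lemma 3 and the resolvent identity, as long as $|W_x|\le\frac12$ on $B$ and $|Y_{ab}|\le\epsilon^{1/3}$ on $\mathcal A$. Indices outside $Q(y,2L)$ then contribute negligibly. All union bounds below therefore involve at most $\tau^{-C}$ events, whatever the size of $\Lambda$.

### Halving

**Lemma 5.** In a regular state, halving is small with overwhelming probability.

*Proof.* Stop the flow when some $|W_x|$ reaches $\frac12$, or when a bound in (S1)–(S4) is attained for the flow up to the current time $t$, with $\tau_x=\tau-t$ on $B$. Until then (R2), (R3), (7) and Lemma 4 hold with larger constants. We show that every bound is improved at the stopping time.

By Itô's formula, $dG_{ab}=-\sum_{x\in B}G_{ax}G_{xb}\,dW_x$. By (M1),
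$$|Y_{ab}|^2\prec\int(P^2)_{ab}\,dt\le C\epsilon .$$
This improves (S1), since $d(\zeta_a-\tau_aG_{aa})=-\tau_a\,dG_{aa}$. With Minkowski's inequality and (9), it also gives $\|Y_{a\cdot}\|_4^2\prec\tau^{\beta/2}(\epsilon/\tau)^{1/2}$. This improves (S2).

Next,
$$dT=T1_BT\,dt+\sum_xT_x\,dW_x,\qquad(T_xf)_a=-2G_{ax}\sum_bG_{ab}f_bG_{bx}.$$
Apply (8) with $w_b=\eta_b^{-1/2}G_{ab}f_b$ and sum over $a$. This gives $\sum_xT_x^*T_x\le C\sqrt\epsilon\,\tau^{-3}$. The trace of this sum is at most $\tau^{-C}$ by Lemma 3. Applying (M2) to the real and imaginary parts, we find $\|T(t)-T\|\prec\tau^{2\beta-1}+\epsilon^{1/4}/\tau$. This improves (S3).

It remains to treat the network. We have $d\eta=-\rho1_B\,dt$, each $\rho_a$ is a martingale, and $|G_{ab}|^2$ has drift $\sum_{x\in B}|G_{ax}|^2|G_{xb}|^2$. Hence
$$d\mathcal E=-\mathcal E\eta^{-2}1_B\mathcal E\,dt+\sum_x\mathcal E_x\,dW_x .$$
For admissible $f$, the vector $q^x=\mathcal E_xf$ is given by
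$$q_a^x=-2\operatorname{Re}\big(\eta_aG_{ax}X^a_x\big),\qquad q_*^x=\sum_{a\in S_1}q_a^x .$$
Here $X^a$ is as in Lemma 4, with $w_b^a=\eta_b^{1/2}\overline{G_{ab}}(f_a-f_b)$. Note that $\sum_{a\in\mathcal O}\eta_a\|w^a\|^2=2\mathcal E(f)$.

Put $Z_x=\sum_{a\in\mathcal O}\eta_a|X_x^a|^2$. By (8),
$$\sum_xZ_x\le\frac C\tau\,\mathcal E(f),\qquad\sum_x\tau^{-1}\|q^x\|_{\ell^2(\mathcal A)}^2\le\frac{C\sqrt\epsilon}\tau\,\mathcal E(f).$$
By Hölder's inequality, (3) and (R2),
$$\|q^x\|_{\ell^{6/5}(\mathcal A)}^2\le C\tau\|G_{x\cdot}\|_3^2Z_x\le C\tau^{1/3}Z_x,\qquad(q_*^x)^2\le CZ_x .$$
Together with (5), these bounds give the key inequality
$$\sum_x\mathcal E_x\Gamma_\circ\mathcal E_x\le\frac{C\sqrt\epsilon}\tau\,\mathcal E. \tag{11}$$

The inverse $\Gamma$ satisfies
$$d\Gamma=\eta^{-2}1_B\,dt-\sum_x\Gamma\mathcal E_x\Gamma\,dW_x+\sum_x\Gamma\mathcal E_x\Gamma\mathcal E_x\Gamma\,dt .$$
The first term integrates to $r+O(\epsilon^{1/3}/\tau)1_B$. By (7) and (11), the integral of the last term lies between $0$ and $C\kappa^2\sqrt\epsilon\,\Gamma_\circ$.

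For the middle term put $A_x=\Gamma_\circ^{-1/2}\Gamma\mathcal E_x\Gamma\Gamma_\circ^{-1/2}$. Then $\sum_xA_x^2\le C\kappa^3\sqrt\epsilon/\tau$. The trace condition of (M2) holds because the entries of $\Gamma_\circ$ are $O(1/\tau)$, and those of $\mathcal E_x$ have absolute sum at most $\tau^{-C}$ by Lemma 3.

Since $\kappa\le\epsilon^{-1/100}$, we obtain $|\Gamma(t)-\Gamma-r|\le\epsilon^{1/5}\Gamma_\circ$ with overwhelming probability. By (7), this improves (S4). ∎

### Closing and inserting

Call $B\subset\mathcal A\cap Q(y,L)$ *closable* if $|B|\le C_1\epsilon^{-0.4}/\tau$ and (R5) remains true when $B$ is closed. The constant $C_1$ is fixed in (14) below. By (R2) and Cauchy–Schwarz, a closable set satisfies
$$\tau\sum_{b\in B}P_{ab}\le C\epsilon^{0.3}\qquad(a\in\mathcal A). \tag{12}$$
In the next two lemmas, the weights $\eta$ are those before the operation.

**Lemma 6.** In a regular state, consider an insertion or the closing of a closable set. It is small if (S5) holds and
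$$\max_{a,b\in\mathcal A}|Y_{ab}|\le\epsilon^{0.38},\qquad\max_{a\in\mathcal A}\sum_b\eta_b|Y_{ab}|^2\le\epsilon^{1/4},\qquad\sum_{a,b}\eta_a\eta_b|Y_{ab}|^2\le\epsilon^{-1/2}. \tag{13}$$

*Proof.* (S1) is immediate, and $\|Y_{a\cdot}\|_4^4\le C\epsilon^{1.01}/\tau$ gives (S2). The absolute row sums of $T'-T$ are at most $C\epsilon^{1/8}/\tau$, which gives (S3).

For (S4), put $\gamma^\#_{ab}=\eta_a\eta_b|Y_{ab}|^2$ for $a,b\in\mathcal O'$. Put $\gamma^\#_{ab}=\gamma_{ab}$ if $a$ or $b$ is newly closed. By (12) and (13), the row sums $s_a$ of $\gamma^\#$ satisfy $s_a\le C\tau\epsilon^{1/4}$ on $\mathcal A'$, $s_a\le C\tau$ on $\mathcal A$, and $\sum_as_a\le C\epsilon^{-1/2}$. In particular $\|s\|_{\ell^{3/2}(\mathcal A)}\le C(\tau/\epsilon)^{1/3}$.

Given $g$ and an admissible $f$ on $\mathcal O'$, extend $f$ by $g$ to the newly closed sites. By (5),
$$\mathcal N:=\tfrac12\sum\gamma^\#_{ab}(f_a-f_b)^2\le2\sum s_af_a^2\le C\big(\epsilon^{1/4}+\tau^{1/3}\epsilon^{-1/2}\big)\mathcal D(f,g).$$
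Let $\mathcal E^-$ be $\mathcal E$ with the edges at newly closed sites deleted. Then
$$\mathcal E^-\le\bar{\mathcal E}\le\mathcal E^-+\mathcal N,\qquad\big|\sqrt{\mathcal E'}-\sqrt{\mathcal E^-}\big|\le\sqrt{\mathcal N}.$$
Since $\mathcal D(f)\le C\kappa\bar{\mathcal E}(f)$, the relative error in (S4) is at most $C\sqrt\kappa\,\epsilon^{1/8}\le\epsilon^{1/10}$. ∎

For a closed site $x$ put $\varphi=G_{x\cdot}/\sqrt{\rho_x}$ and $\mu=|\varphi|^2$. Call $x$ *harmless* if $\mu\le\epsilon^{0.38}$ on $\mathcal A$.

Changing $v_x$ by $s$ gives $Y_{ab}=-G_{ax}G_{xb}/(s^{-1}+G_{xx})$, so $|Y_{ab}|\le|\varphi_a||\varphi_b|$ for every real $s$. By (3) and Lemmas 3 and 6, **every insertion at a harmless site is small.**

To make $x$ harmless, we close the set
$$F_x=\{a\in\mathcal A:\ \mu_a+\tau(P\mu)_a>\epsilon^{0.4}\}.$$
By (4) and the triangle inequality, $\sum_{a\in\mathcal A}e^{c'\tau\operatorname{dist}_0(x,a)}(\mu+\tau P\mu)_a\le C_1/\tau$. Hence
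$$|F_x|\le C_1\epsilon^{-0.4}/\tau,\qquad\operatorname{dist}_0(x,a)\le C\tau^{-1}\log\tau^{-1}\quad(a\in F_x). \tag{14}$$

**Lemma 7.** In a regular state, closing a closable set $B$ is small with overwhelming probability. If $B=F_x$, then with probability at least $c$ the operation is small and $x$ is harmless afterwards.

*Proof.* Now
$$dG=-G\,dW\,G+GwG\,dt,\qquad w_b=1_B(b)\big(G_{bb}(t)-\zeta_b(0)/\tau\big).$$
Stop when some $|W_b|$ reaches $\frac12$ or a bound in (13) is attained. Until then $\|w\|_\infty\le2\epsilon^{1/4}$ and $\sum_b\eta_b|G_{ab}|^2\le C$ for $a\in\mathcal A$. Also (R2) and (12) hold with larger constants.

We bound the martingale part of $Y$ by (M1). We bound the drift by Cauchy–Schwarz, using (12) and $\|\eta^{1/2}G1_B\|_{\rm HS}^2\le C|B|$. The resulting bounds, in the sense of $\prec$, are:

| Quantity | Martingale part | Drift part |
|---|---|---|
| $\lvert Y_{ab}\rvert^2$ | $\epsilon$ | $\epsilon^{1/2}\epsilon^{0.6}$ |
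| $\sum_b\eta_b\lvert Y_{ab}\rvert^2$ | $\epsilon^{0.3}$ | $\epsilon^{1/2}\epsilon^{0.3}\,\tau\lvert B\rvert$ |
| $\sum_{a,b}\eta_a\eta_b\lvert Y_{ab}\rvert^2$ | $\tau\lvert B\rvert$ | $\epsilon^{1/2}(\tau\lvert B\rvert)^2$ |

Since $\tau|B|\le C\epsilon^{-0.4}$, these improve (13). Lemma 6 gives the first claim.

Now let $B=F_x$. Put $\varphi_t=G_{x\cdot}(t)/\sqrt{\rho_x(0)}$ and $\mu_t=|\varphi_t|^2$. We have $\|\mu_0\|_{\ell^1(\mathcal A)}\le C_1/\tau$. Stop also when $\|\mu_t\|_{\ell^1(B)}=4C_1/\tau$.

Let $\delta_a=\sup_t|\varphi_t(a)-\varphi_0(a)|^2$. By (12) the drift of $\varphi_t(a)$ integrates to $O(\epsilon^{0.4})$, so
$$\delta_a\prec\int(P_t1_B\mu_t)_a\,dt+\epsilon^{0.8}. \tag{15}$$
By (12), $\|\delta\|_{\ell^1(B)}\prec\epsilon^{0.3}/\tau$. So with overwhelming probability the new stopping rule is not triggered.

By (15) and (R2), $\|\delta\|_{\ell^2(B)}\prec(\epsilon/\tau)^{1/2}$. Substitute $\mu_t\le2\mu_0+2\delta$ and $(P_t)_{ab}\prec(P_0)_{ab}+\epsilon$ into (15). This gives $\delta_a\prec\tau(P_0\mu_0)_a+\epsilon^{0.8}$. By the definition of $F_x$,
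$$\mu_\tau(a)\prec\epsilon^{0.4}\qquad(a\in\mathcal A\setminus B). \tag{16}$$

It remains to bound the normalization $Z_t=\rho_x(t)/\rho_x(0)$ from below. Its drift integrates to $O(\epsilon^{1/4})$. Since $\operatorname{Im}G\ge0$, we have $|\operatorname{Im}(G_{xb}^2)|^2\le4|G_{xb}|^2\rho_x\rho_b$. Thus $d\langle Z\rangle\le CZ\,dt/\tau$.

The stopped process therefore has mean $1+o(1)$ and bounded second moment. By the Paley–Zygmund inequality, $Z_\tau\ge\frac12$ with probability at least $c$. Together with (16), this makes $x$ harmless. ∎

## 5. Adding up small operations

A *round* at scale $\tau$ starts from a state with $\tau_a=\tau$ and $\zeta_a=\tau G_{aa}$ on $\mathcal A$. It consists of finitely many small operations, each applied to a regular state, such that every cube of radius $L$ contains at most
$$n=\tau^{-\beta/20}$$
centres, counted with multiplicity. Either every open site is halved once, or none is. At the end, all $\tau_a$ have a common value $\tau'$.

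**Lemma 8.** After any initial part of a round, $|\zeta_a-\tau_aG_{aa}|\le\tau\epsilon^{0.3}$. The total changes, on the sites still open, satisfy
$$\begin{gathered}|Y_{ab}|\le C\epsilon^{0.3},\qquad\|Y_{a\cdot}\|_4\le\tau^{\beta/10}(\epsilon/\tau)^{1/4},\\ \|T'-T\|\le\tau^{\beta/10}\tau^{\beta-1},\qquad|K'-K|\le\epsilon^{1/20}\Gamma_\circ .\end{gathered} \tag{17}$$
If the final state is regular, then $\zeta$ can be corrected so that $\zeta_a=\tau'G_{aa}$ on the open sites and (17) still holds.

*Proof.* By (S5), up to negligible errors an operation centred at $y$ affects only entries in $Q(y,2L)^2$. These cubes overlap at most $Cn$ times. So the bounds (S1)–(S3) add up with the loss of a factor $Cn$. This proves all the bounds except the one on $K$.

*Localizing the network error.* For a single operation put $\mathcal M=\mathcal E'-\bar{\mathcal E}$. We claim that for admissible $f$ and any $g$,
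$$|\mathcal M(f)|\le C\epsilon^{1/10}\sum_ze^{-|z-y|/L}\,\mathsf e_z(f,g). \tag{18}$$

Regard $\mathcal M$ as a form on all bounded functions on $\mathcal O'$. It is invariant under adding constants, so $\mathcal M(f)=\sum\mathfrak m_{ab}(f_a-f_b)^2$.

The coefficients $\mathfrak m_{ab}$ obey a bound of the form (S5). For $\mathcal E'-\mathcal E$ this follows from (S5) and Lemma 3. For the rest, (10) gives $\bar{\mathcal E}-\mathcal E=-(p-\gamma)1_B\Xi1_B(p-\gamma)$ with $0\le\Xi\le\Gamma_{BB}\le\tau^{-C}$, and Lemma 3 applies again. For an insertion, $\Xi=0$.

Suppose first that $L\le c_0R$ with $c_0$ small. Then $Q(y,3L)$ meets at most one reservoir. Let $\chi$ equal $1$ on $Q(y,2L)$ and $0$ outside $Q(y,3L)$, with $|\nabla\chi|\le C/L$. Choose a constant $s$ as follows.

- If $Q(y,3L)$ meets no reservoir, let $s$ be the mean of $g$ on $Q(y,4L)$.
- Otherwise let $s$ be the value of $f$ on that reservoir. The reservoir then fills a fixed fraction of $Q(y,4L)$.

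If $L>c_0R$, enlarge these cubes by a constant factor so that the smallest contains $\Lambda\cup S_1$, and take $s=0$.

In every case $\tilde f=\chi(f-s)$ is admissible. With $\tilde g=\chi(g-s)$, the Poincaré inequality gives $\mathcal D(\tilde f,\tilde g)\le C\sum_{|z-y|\le CL}\mathsf e_z(f,g)$. By (S4) and (7), $|\mathcal M(\tilde f)|\le C\epsilon^{1/10}\mathcal D(\tilde f,\tilde g)$.

The difference $\mathcal M(f)-\mathcal M(\tilde f)$ involves only pairs with an endpoint outside $Q(y,2L)$. Summing along paths gives
$$(f_a-s)^2\le(L+|a-y|)^C\sum_{|z-y|\le|a-y|+CL}\mathsf e_z(f,g).$$
The decay of $\mathfrak m$ makes this difference a negligible multiple of the sum in (18). This proves (18).

*Summing the errors.* Let $\mathcal E$ be the form at the start of the round and $\mathcal E'$ the current form. Iterating (10),
$$\mathcal E'(f)=\min_{\hat f}\Big\{\mathcal E(\hat f)+\sum_{a\text{ halved}}(f_a-\hat f_a)^2/r_a+\sum_i\mathcal M_i(f^i)\Big\}.$$
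Here $\hat f$ may differ from $f$ at halved or newly closed sites. The function $f^i$ equals $f$ at the sites halved in the first $i$ operations, and $\hat f$ elsewhere.

By (18),
$$\sum_i|\mathcal M_i(f^i)|\le Cn\epsilon^{1/10}\Big(\mathcal D(\hat f)+\tau\sum_{a\text{ halved}}(f_a-\hat f_a)^2\Big).$$
By (7) and $r_a\asymp1/\tau$, this is at most $Cn\kappa\epsilon^{1/10}$ times the first two terms in the minimum. Hence $|\Gamma'-\Gamma-r|\le Cn\kappa^2\epsilon^{1/10}\Gamma_\circ$. Since $r_a=1/p'_a-1/p_a+O(\epsilon^{0.3}/\tau)$, the bound on $K$ follows with room to spare.

*The correction.* Let $G$ now be the resolvent at the end of the round. Adding $u\in\ell^\infty(\mathcal A)$ to $\zeta$ gives $G^u=G+GuG^u$. The equation to be solved is
$$(1-\tau'T)u=\tau'\operatorname{diag}G-\zeta+\tau'\operatorname{diag}(GuG^uuG).$$

We claim that $\|(1-\tau'T)^{-1}\|_{\ell^\infty\to\ell^\infty}\le C$. This norm is the analogue of the stability parameter of [1]. The absolute row sums of $\tau'T$ are bounded, and its entries are negligible beyond distance $L$. By (R3) and Cauchy–Schwarz, $\|(\tau'T)^j\|_{\ell^\infty\to\ell^\infty}\le C_jL^{d/2}\tau^{\beta j}$. This is below $\frac12$ for a fixed large $j$, which proves the claim.

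The last term of the equation is $O(\|u\|_\infty^2/\tau)$, with Lipschitz constant $O(\|u\|_\infty/\tau)$. The contraction principle gives a solution with $\|u\|_\infty\le C\tau\epsilon^{0.3}$.

The entries of $G^u-G$ on $\mathcal A$ are $O(\epsilon^{0.3})$, and its rows have $\ell^2$ norm $O(\epsilon^{0.3}\tau^{-1/2})$. So the fourth powers of their $\ell^4$ norms are $O(\epsilon^{1.2}/\tau)$, and $T$ changes by $O(\epsilon^{0.3}/\tau)$. Finally,
$$[G^u,f]=(1+G^uu)[G,f](1+uG^u).$$
By (3), $\mathcal E$ therefore changes by a factor $1+O(\epsilon^{0.3})$. All these changes fit within (17). ∎

Suppose we start from the initial state and perform at most two corrected rounds at each scale $2^{-j}\tau_0$. Summing (17) as geometric series gives, at any moment at scale $\tau$,
$$\max_{a,b\in\mathcal A}|G_{ab}-M_{ab}|\le C\tau_0^{0.3\alpha},\qquad|K-K_0|\le C\tau^{\alpha/20-1}1_{\mathcal A}+C\tau_0^{\alpha/20}\mathcal G. \tag{19}$$
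In the same way, (17) and Lemma 2 give (R2) and (R3). By induction over the operations, **the state stays regular as long as (R5) holds.**

## 6. The multiscale construction

Define the classical conductance
$$\mathsf g_R^{\rm cl}=4/(\Gamma_0)_{**}=4\min\{\mathcal E_0(f):f|_{S_1}=1,\ f|_{S_0}=0\}.$$

**Proposition 9.** There is $c_1>0$ such that for every $N$, all small $\lambda$, all $R\ge\lambda^{-2}$, $E\in J$ and $a,b\in\Lambda$,
$$\mathbb P\big(|G^\Lambda_{ab}(E)-M_{ab}(E)|>\lambda^{c_1}\big)\le\lambda^N,\qquad\mathbb P\big(|\mathsf g_R/\mathsf g_R^{\rm cl}-1|>\lambda^{c_1}\big)\le R^{-N}.$$

*Proof.* Write $V_x=W_x(\tau_0)$. Each halving or closing uses the next unused increments of these Brownian motions. Its set $B$ will depend only on the past, so Lemmas 5 and 7 apply conditionally on the past.

If the true increments do not give a small operation, we use instead an auxiliary sample conditioned to give a small one, and we declare all sites of $B$ *pending*. Thus every operation actually performed is small. A pending site stays pending until its true value $V_x$ is inserted.

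**The schedule.** Put $D=\lceil140d/\beta\rceil$ and $t_0=\tau_0$. Let $t_k$ be the largest number $2^{-j}\tau_0$ not exceeding $t_{k-1}^D$. Put
$$L_k=\lceil t_k^{-6}\rceil,\qquad n_k=3D(13L_{k-1})^d .$$
*Era $k\ge1$* consists of halving rounds from scale $t_{k-1}$ down to $t_k$, followed by one repair round at scale $\tau=t_k$. Every round ends with the correction of Lemma 8. Let $\mathcal P_k$ be the pending set after era $k$, with $\mathcal P_0=\emptyset$.

In a *halving round*, tile $\mathbb Z^d$ by cubes of side $L$ and halve the open sites of each cube in turn. Each cube is one *task*.

In the *repair round*, select those $x\in\mathcal P_{k-1}$ with $|\mathcal P_{k-1}\cap Q(x,2L_k)|\le n_k$. For each selected $x$, in a fixed order, perform the following task, centred at $x$.

1. Close $\{x\}$ if it is open. The value $V_x$ is now known.
2. While $x$ is not harmless, close the current set $F_x$. Do this at most $\lceil\log^2\tau\rceil$ times.
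3. If $x$ is harmless, insert $v_x=V_x$.

A task *fails* if it needs an auxiliary sample, or if it is a repair that ends without an insertion.

The schedule stops on reaching the first scale with $\tau\le|\Lambda|^{-1}$. There, as a last task, we close all remaining open sites. They form a closable set.

**The repair round is legitimate.** A cube of radius $L$ contains at most $n_k$ selected sites. It therefore contains at most $\tau^{-7d/D}\le n$ centres.

We check by induction that each set to be closed preserves (R5). At the start of the round, clusters have diameter at most $t_{k-1}^{-4}\le\tau^{-1}$. By (14) and (R5), $F_x\subset Q(x,L/2)$.

By (14), each $a\in F_x$ is joined to $x$ by a path with at most $C\tau^{-1}\log\tau^{-1}$ edges of length $1$. Consider the part of this path after its last visit to $x$ or to a site closed earlier in the round. It shows that $a$ is within distance $\tau^{-3}$ of $x$ or of such a site.

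Iterating, we get a chain with steps at most $\tau^{-3}$ that ends at a selected site. Its other members are closed by distinct operations. There are at most $n$ of them, since otherwise more than $n$ centres would lie in $Q(a,L)$.

Hence every cluster changed in this round lies in the union of the cubes of radius $2n\tau^{-3}$ about selected sites. The components of this union have diameter at most $Cn^2\tau^{-3}\le\tau^{-4}$. So (R5) persists, every state is regular, and (19) holds surely.

**Pending sites are rare.** Fix $N_1\ge14dD$, and then $N_2$ much larger. By Lemmas 5 and 7, a task at scale $\tau$ fails with conditional probability at most $\tau^{N_2}$, once $\lambda$ is small. Here we used that $(1-c)^{\log^2\tau}$ is negligible.

List all potential tasks in their deterministic order, and count those not performed as successes. The failure indicators are then dominated by independent Bernoulli variables with these parameters.

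Using the independent variables, define $\mathcal P_0^*=\emptyset$. Let $x\in\mathcal P_k^*$ if either

- $|\mathcal P_{k-1}^*\cap Q(x,2L_k)|>n_k$, or
- some task of era $k$ centred in $Q(x,L_k)$ fails.

By induction, $\mathcal P_k\subset\mathcal P_k^*$, and the event $\{x\in\mathcal P_k^*\}$ depends only on tasks centred in $Q(x,3L_k)$.

Any set of more than $n_k$ sites contains $3D$ sites at mutual distance greater than $6L_{k-1}$. So $b_k=\sup_x\mathbb P(x\in\mathcal P_k^*)$ satisfies
$$b_k\le\big((5L_k)^db_{k-1}\big)^{3D}+L_k^{d+1}t_{k-1}^{N_2}.$$
If $b_{k-1}\le t_{k-1}^{N_1}$, the first term is at most $t_{k-1}^{3DN_1/2}\le\frac12t_k^{N_1}$. So is the second, by the choice of $N_2$. Therefore $b_k\le t_k^{N_1}$ for all $k$.

**Conclusion.** Suppose the schedule stops during era $k$. Then $|\Lambda|\le2t_{k-1}^{-D}$. The probability that any site is pending at the end is at most
$$|\Lambda|\,b_{k-1}+|\Lambda|^2t_{k-1}^{N_2}\le R^{-N},$$
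provided $N_1$ is large.

If no site is pending, the final resolvent is exactly $G^\Lambda(E)$, and the final network has $\Gamma_{**}=4/\mathsf g_R$. By (19) and (6),
$$|\Gamma_{**}-(\Gamma_0)_{**}|\le C\tau_0^{\alpha/20}(\Gamma_0)_{**}.$$
This proves the second bound.

A site $a$ is closed before the last task only if $\mathcal P_{j-1}$ meets $Q(a,L_j)$ for some $j$. This has probability at most $\sum_jt_{j-1}^{N_1/2}$. If $a$ and $b$ both stay open until the last task, then (19) and (S1) give $|G_{ab}-M_{ab}|\le C\tau_0^{0.3\alpha}$ in the final state. This proves the first bound. ∎

## 7. Proof of Theorem 1

Let $J'$ be a finite union of compact intervals that satisfies the same hypothesis as $J$ and contains $J$ in its interior. We apply Proposition 9 on $J'$.

**(a)** Choose $U_0,U_1$ with $0\in U_0\setminus\overline{U_1}$, so that $\Lambda$ exhausts $\mathbb Z^d$. For $\operatorname{Im}z>0$,
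$$G^\Lambda(z)-(H-z)^{-1}=G^\Lambda(z)(V+\lambda^2m)1_{\Lambda^c}(H-z)^{-1},$$
which tends to $0$ strongly as $R\to\infty$.

For $\phi\in\{\delta_x,\delta_y,\delta_x+\delta_y\}$ put
$$\Phi_R(z)=\big(\langle\phi,G^\Lambda(z)\phi\rangle+i\big)^{-1}-\big(\langle\phi,M(z)\phi\rangle+i\big)^{-1}.$$
This function is analytic in the upper half-plane, bounded by $2$, and continuous up to $J'$. So $(|\Phi_R|-4\lambda^{c_1})_+$ is bounded and subharmonic. By Proposition 9,
$$\mathbb E\big(|\Phi_R(z)|-4\lambda^{c_1}\big)_+\le C\lambda^N+2\,\mathsf h_z(\mathbb R\setminus J'),$$
where $\mathsf h_z$ is harmonic measure.

Let $R\to\infty$, then let $z\to E\in J$, and apply Markov's inequality. Since $|M_{xy}(E)|\le\|h\|_1\le C\log\lambda^{-1}$, inverting $w\mapsto(w+i)^{-1}$ costs only a factor $C\log^2\lambda$. Polarization and the symmetry of the resolvent give (a).

**(b)** Apply (a) on $J'$. By Fubini's theorem, for almost every $E\in J'$ we have $\operatorname{Im}(H-E-i0)^{-1}_{00}>0$ with probability at least $\frac12$.

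We use a theorem of Jakšić and Last [17, Corollary 1.1.3], as is done in [11]. For the Anderson model on $\mathbb Z^d$ with an absolutely continuous single-site law, there is a deterministic set $\mathsf S$ that is almost surely an essential support of the absolutely continuous spectrum and almost surely carries no singular spectral measure.

It follows that $J'\setminus\mathsf S$ has Lebesgue measure zero. By the Wegner estimate, a fixed null set almost surely carries no spectral measure. This proves (b).

**(c)** By Proposition 9 and the Borel–Cantelli lemma, it suffices to show that $R^{2-d}\mathsf g_R^{\rm cl}\to\sigma_\lambda\operatorname{Cap}$.

Given $f$, put $\Psi_R(u)=f(\lfloor Ru\rfloor)$. Then
$$4R^{2-d}\mathcal E_0(f)=2\eta_0^2\sum_x|M_{0x}|^2\,\big\|R\big(\Psi_R(\cdot+x/R)-\Psi_R\big)\big\|_{L^2(\mathbb R^d)}^2 .$$
If $f=\Psi(\cdot/R)$ for a smooth test function $\Psi$, this tends to $\sigma_\lambda\int|\nabla\Psi|^2$, by cubic symmetry and the exponential decay of $M$. This gives the upper bound.

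Conversely, the minimizers satisfy $0\le\Psi_R\le1$. Any weak $L^2$ limit $\Psi$ equals $1$ on $U_1$ and $0$ outside $U_0$. By weak lower semicontinuity and Fatou's lemma, the lower limit along such a subsequence is at least $\sigma_\lambda\int|\nabla\Psi|^2\ge\sigma_\lambda\operatorname{Cap}$.

Finally, as $\lambda\to0$, Plancherel's identity and the coarea formula give
$$\sigma_\lambda=2\eta_0^2\int(\partial_1e)^2|h|^4\,dk\sim\frac\pi{\eta_0}\int(\partial_1e)^2\,\delta(e-E)\,dk,\qquad\eta_0\sim\pi\lambda^2\int\delta(e-E)\,dk .$$
This proves the last assertion. ∎

## References

1. L. Erdős, A. Knowles, H.-T. Yau, J. Yin, *The local semicircle law for a general class of random matrices*, arXiv:1212.0164.
2. H.-T. Yau, J. Yin, *Delocalization of one-dimensional random band matrices*, preprint, 2025.
3. S. Dubova, K. Yang, H.-T. Yau, J. Yin, *Delocalization of two-dimensional random band matrices*, arXiv:2503.07606.
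4. S. Dubova, F. Yang, H.-T. Yau, J. Yin, *Delocalization of non-mean-field random matrices in dimensions $d\ge3$*, preprint, 2025.
5. J. Fan, F. Yang, J. Yin, *Localization lengths of power-law random band matrices*, arXiv:2604.12248.
6. X. Lai, F. Yang, *Localization lengths for two-dimensional random band matrices: exponential lower bounds*, arXiv:2609.24426.
7. A. Klein, *Extended states in the Anderson model on the Bethe lattice*, Adv. Math. 133 (1998).
8. L. Erdős, M. Salmhofer, H.-T. Yau, *Quantum diffusion for the Anderson model in the scaling limit*, arXiv:math-ph/0502025.
9. A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, arXiv:2506.06468.
10. OpenAI, preprint on absolutely continuous spectrum for the weakly disordered Anderson model in dimensions $d\ge3$, October 2026.
11. *Extended states on the Bethe lattice revisited*, arXiv:2610.11611, Appendix B.
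12. P. Biane, *On the free convolution with a semi-circular distribution*, Indiana Univ. Math. J. 46 (1997).
13. J. Fröhlich, T. Spencer, *Absence of diffusion in the Anderson tight binding model for large disorder or low energy*, Comm. Math. Phys. 88 (1983).
14. M. Aizenman, S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Comm. Math. Phys. 157 (1993).
15. P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).
16. R. Kyng, S. Sachdeva, *Approximate Gaussian elimination for Laplacians: fast, sparse, and simple*, FOCS 2016.
17. V. Jakšić, Y. Last, *Spectral structure of Anderson type Hamiltonians*, Invent. Math. 141 (2000).
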